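\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sz}{\mathrm{Sz}}
\newcommand{\GaL}{\Gamma\mathrm{L}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} #2\medskip}

\begin{document}

\title[Bertram's inequality]{Bertram's inequality for the class number holds for all but finitely many finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite group $G$ has at least $(3/4-o(1))\log_2|G|$ conjugacy classes. Hence the conjectured inequality $k(G)>\log_3|G|$ has at most finitely many exceptions. We first show that a group with few classes is close to a $p$-group whose lower central factors are finite fields of a common size. We then count commuting pairs in such a group, using a Chevalley--Warning argument to show that the relevant elements have large order.
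\end{abstract}

\maketitle

\section{Introduction}

Our subject is the problem of bounding the number $k(G)$ of conjugacy classes of a finite group $G$ from below in terms of $|G|$. All logarithms are to the base $2$ unless we indicate otherwise.

Landau \cite{La} showed that $k(G)$ tends to infinity with $|G|$, and Problem~3 in Brauer's list \cite{Br} asks for a good rate. Pyber \cite{Py} proved that $k(G)\ge c\log|G|/(\log\log|G|)^8$. The exponent $8$ was lowered to $7$ by Keller \cite{Ke}, and to $3+\epsilon$ by Baumeister, Mar\'oti and Tong-Viet \cite{BMT}. For solvable groups it can be taken to be $1$ \cite{Ke}. A logarithmic bound has long been expected, and Bertram \cite{Be} asked whether $k(G)>\log_3|G|$ for every $G$. This is true for supersolvable groups \cite{Ca} and for groups with trivial solvable radical \cite{BMT}. For nilpotent groups Jaikin-Zapirain \cite{JZ} obtained a superlogarithmic bound.

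We answer Bertram's question up to finitely many groups.

\begin{theorem}\label{A}
All but finitely many finite groups $G$ satisfy
\[k(G)>\ln|G|>\log_3|G|.\]
\end{theorem}

Since $3/4>\ln 2$, this is a consequence of the next result.

\begin{theorem}\label{B}
Let $\epsilon>0$. Then $k(G)\ge(3/4-\epsilon)\log_2|G|$ for every sufficiently large finite group $G$.
\end{theorem}

Bertram's inequality was the motivation for the bound of Hung, Keller and Yang \cite{HKY} on odd-degree representations. If $P$ is a Sylow $p$-subgroup of $G$, then the McKay theorem \cite{CS} gives $|\Irr_{p'}(G)|=k(\bN_G(P)/P')$. Thus $|\Irr_{p'}(G)|>\ln|\bN_G(P):P'|$ as soon as this index exceeds an absolute constant.

We now describe the proof. For a normal subgroup $N$, the class number is at least the average over $x\in G$ of $|\bC_N(x)|$ times the order of $xN$. Playing element orders against centralizers in this way is an idea from \cite{JZ}. Suppose that $G$ is close to a $p$-group with $n$ chief factors, each of order $q$. A section made of $m$ of these factors carries at least $m$ orbits. If the elements fixing its vectors have order about $n/m$, then the section accounts for about $n$ classes. Letting $m$ run through $\log q$ different scales should then give $n\log q$ classes. The main difficulty is to justify the claim on element orders when $p$ is odd and the abelian normal sections have large exponent. This is done in Section~\ref{orders}.

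The classification of finite simple groups is used in Lemma~\ref{fitting} and in Sections~\ref{linear} and~\ref{structure}. We do not show that the exceptional set in Theorem~\ref{A} is empty, and we do not decide whether $k(G)/\log|G|$ tends to infinity.

\section{Some preliminary results}

We write $x_p$ and $x_{p'}$ for the $p$-part and $p'$-part of $x$, and $\EE_x$ for the average over $x\in G$. Thus $k(G)=\EE_x|\bC_G(x)|$. We often use the fact that an automorphism of a finite group has at least as many fixed points on the group as on any invariant section.

\begin{lemma}\label{fitting}
If $k$ is large and $k(G)\le k$, then $\log|G:\bF(G)|\le(\log k)^4$.
\end{lemma}

\begin{proof}
Let $R$ be the solvable radical. By \cite[Theorem 2.1]{BMT}, we have $\log|G:R|=O((\log k)^{7/2})$. By \cite[Theorem B]{Ke}, there is an absolute $\beta>0$ with $|R/\Phi(R)|^\beta\le k(R/\Phi(R))\le k|G:R|$.
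\end{proof}

\begin{lemma}\label{pairs}
Let $N\unlhd G$, let $o(x)$ be the order of $xN$, and put $\psi(m)=m\prod_{r\mid m}(1+1/r)$, where $r$ runs over primes. Then
\[k(G)\ge\EE_x\,\psi(o(x))\,|\bC_N(x)|.\]
\end{lemma}

\begin{proof}
We count the commuting pairs of $G$ whose image generates a given cyclic subgroup $\langle\bar x\rangle$ of $G/N$, of order $m$. The group $\GL_2(\mathbb Z)$ acts on commuting pairs, and it is transitive on the $\varphi(m)\psi(m)$ generating pairs of $\langle\bar x\rangle$. So each generating pair has as many commuting lifts as $(\bar x,1)$, namely $\sum_{x\in\bar x}|\bC_N(x)|$. Now sum over all cyclic subgroups and divide by $|G|$.
\end{proof}

\begin{lemma}\label{norm}
Let $A$ be an abelian normal $p$-subgroup of $G$, written additively, and let $s\ge1$. Then $p^{2s}A$ has at most $4k(G)/p^s$ composition factors as a $G$-module.
\end{lemma}

\begin{proof}
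Let $X$ be the set of elements of order $p^s$ in $p^sA$, and let $\Omega$ be the kernel of multiplication by $p^s$ on $A$. Suppose that $x$ fixes $v=p^sv_1\in X$, and let $p^i$ be the $p$-part of the order $e$ of $xA$. Then $u=\sum_{j<e}x^jv_1$ is fixed by $x$, and $p^su=ev$. If $i<s$, it follows that $|\bC_A(x)|\ge p^{s-i}|\bC_\Omega(x)|$. In all cases $e|\bC_A(x)|\ge p^s|\bC_\Omega(x)|$. By Lemma~\ref{pairs}, $G$ has at most $k(G)/p^s$ orbits on $X$.

Multiplication by $p^{s-1}$ maps $X$ onto the elements of order $p$ in $p^{2s-1}A$. Hence $p^{2s-1}A/p^{2s}A$ has at most $k(G)/p^s$ composition factors, and so has its quotient $p^{2s}A/p^{2s+1}A$. Summing over $s$ gives the result.
\end{proof}

The next inequality is of the type introduced by Brauer and Fowler \cite{BF}.

\begin{lemma}\label{FS}
For all $x\in G$ we have $|\bC_G(x^2)|\le k(G)|\bC_G(x)|^2$.
\end{lemma}

\begin{proof}
The element $x^2$ has at least $|\bC_G(x^2):\bC_G(x)|$ square roots. By the Frobenius--Schur formula it has at most $\sum_\chi|\chi(x^2)|\le(k(G)|\bC_G(x^2)|)^{1/2}$ of them.
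\end{proof}

We also need a known form of Warning's theorem; compare \cite{Wi}.

\begin{lemma}\label{warning}
Let $e$ be a power of $p$, and let $f_1,\dots,f_r$ be integer polynomials in $N$ variables, of degree at most $U$ and without constant term. Then all the $f_i$ vanish modulo $e$ at no fewer than $2^{N-rUe}$ points of $\{0,1\}^N$.
\end{lemma}

\begin{proof}
On $\{0,1\}^N$ the function $\prod_i\binom{f_i-1}{e-1}$ is a multilinear integer polynomial of degree at most $rUe$. It is nonzero modulo $p$ exactly at the points in question, which include $0$. A nonzero multilinear polynomial of degree $D$ over a field is nonzero at $2^{N-D}$ or more points of the cube.
\end{proof}

For $\epsilon\in\{0,1\}^N$ and $I\subseteq\{1,\dots,N\}$, put $\epsilon^I=\prod_{i\in I}\epsilon_i$. Note that $[g^{\epsilon^I},h^{\epsilon^J}]=[g,h]^{\epsilon^{I\cup J}}$.

\begin{lemma}\label{engel}
Let $P\unlhd G$ be a $p$-group with lower central series $(\gamma_i)$, and let $1\le\omega\le b$. Let $g,h\in\gamma_b$ be fixed by $y\in G$ modulo $\gamma_{b+\omega}$. Suppose that $(yh^sg^{s'})^p\equiv y^p$ modulo $\gamma_{pb+\omega}$ for $0\le s<p$ and $s'\in\{0,1\}$. Then $[g,{}_{p-1}h]\in\gamma_{pb+\omega}$.
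\end{lemma}

\begin{proof}
In the free group on symbols $g_i,h_i$ consider
\[\Psi(\epsilon)=\prod_{i=p-1}^{0}h_i^{\epsilon_1+\dots+\epsilon_{p-1}}g_i^{\epsilon_p}\qquad(\epsilon\in\{0,1\}^p).\]
Order the subsets $I$ by size. There is a unique expression $\Psi=\prod_Ic_I^{\epsilon^I}$. By the Hall--Petrescu collection argument, the last coefficient $c$ is a product of commutators, each with at least $p-1$ entries among the $h_i$ and at least one among the $g_i$.

Substitute $h_i=h^{y^i}$ and $g_i=g^{y^i}$. Modulo $\gamma_{pb+\omega}$ the map $\Psi$ becomes trivial, and hence so does $c$. The value of $c$ modulo $\gamma_{pb+\omega}$ depends only on the entries modulo $\gamma_{b+\omega}$. So $c$ is also trivial for $h_i=h$ and $g_i=g$.

With this substitution $c$ equals $[g,{}_{p-1}h]^\lambda$ modulo commutators of weight $p+1$, for an integer $\lambda$ depending only on $p$. To compute $\lambda$, let $h$ and $g$ be the standard top and base generators of $C_p\wr C_p$, and put $\zeta=[g,{}_{p-1}h]\neq1$. Then $\Psi=\zeta^{\epsilon_p(1-\prod_{i<p}(1-\epsilon_i))}$, so $c=\zeta^{\pm1}$. Thus $p\nmid\lambda$.
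\end{proof}

\section{Linear groups with few orbits}\label{linear}

Let $K$ be a large number. We call a quantity \emph{small} if it is at most $\exp((\log K)^C)$ for a suitable constant $C$, and we call a group small if its order is small. The symbol $\Lambda$ denotes a small number which may change from one occurrence to the next. Modules in this section are finite, are taken over a prime field, and satisfy $\log|V|\le K$.

For a group $X$ acting on an $\FF_p$-module $V$, let $\kappa(X,V)$ be the number of $X$-orbits of pairs $(v,t)$, where $0\ne v\in V$ and $t\in X$ is a $p'$-element fixing $v$. It bounds both the number of orbits on $V\setminus\{0\}$ and the number of classes of $p'$-elements with a nonzero fixed vector. It does not increase when $X$ is replaced by $X/\bC_X(V)$.

\begin{lemma}\label{smallorder}
Let $V$ be an $\FF_pX$-module. If the powers of a $p'$-element $g$ lie in at most $K$ classes of $X$, then $g$ has small order on $V$.
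\end{lemma}

\begin{proof}
The order has at most $\log K$ prime divisors. If a prime power $m$ divides it, then every primitive $m$th root of unity is an eigenvalue of a power of $g$. So $\varphi(m)\le K\dim V\le K^2$.
\end{proof}

For large $a$, the alternating group $A_a$ contains $C_m\times C_m$ for some $m$ which is prime to $2p$ and has at least $a^{1/3}$ prime divisors. So in a group with at most $K$ classes of $p'$-elements, all alternating composition factors are small.

Babai and Pyber \cite[Theorem 1]{BP} proved that a permutation group of degree $d$, with no composition factor $A_a$ for $a>t\ge4$, has at least $2^{cd/t}$ orbits on subsets. We use this in the following form.

\begin{lemma}\label{sets}
If a permutation group has at most $K^2$ orbits on subsets and its alternating composition factors are small, then its degree is $(\log K)^{O(1)}$. \qed
\end{lemma}

\begin{lemma}\label{primitive}
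Let $X\le\GL(W)$ be irreducible and primitive, and let $Z$ be a maximal abelian normal subgroup. Then $Z$ is cyclic and spans a field, and $X$ has at most $\log K$ components. If $S\unlhd X$ is a product of components and the remaining components are small, then $|X:SZ|$ is small.
\end{lemma}

\begin{proof}
Normal subgroups of $X$ act homogeneously. This gives the statement on $Z$, and shows that $A=\bC_X(Z)$ has index at most $K$. The characteristic abelian subgroups of $\bF(A)$ lie in $Z$, so $\bF(A)$ has class at most $2$ and centre $Z$. The group $\bF^*(A)$ has a faithful absolutely irreducible representation of degree at most $K$. Hence $|\bF(A):Z|\le K^2$, and there are at most $\log K$ components.

Put $Y=\bC_A(S)$. Since $|\Out(T)|=O(\log|T|)$ for simple groups $T$, the index $|A:SY|\le|\Out(S)|$ is small. The group $\bF^*(Y)$ has centre $Z$, of small index $m$. So $Y/Z$ embeds in the group of automorphisms of $\bF^*(Y)$ that are trivial on $Z$, which has order at most $m^{1+\log m}$.
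\end{proof}

\begin{proposition}\label{classify}
Let $X\le\GL(V)$ be irreducible over $\FF_p$, with $\kappa(X,V)\le K$. Then one of the following holds.
\begin{itemize}
\item[(i)] $|V|$ is small.
\item[(ii)] $X\le\GaL_1(|V|)$.
\item[(iii)] $X$ has a normal subgroup $S\cong\SL_2(q_1)$ or $\Sz(q_1)$, where $q_1>9$ is a power of $p$, and $V$ is a sum of natural modules for $S$. Moreover $X/S$ is solvable, $|V|\le\Lambda q_1^8$, and $|X:SZ|$ is small for a cyclic normal $p'$-subgroup $Z$.
\end{itemize}
\end{proposition}

\begin{proof}
Assume that $|V|$ is not small. We have $|V|-1\le K|X|$. By Lemma~\ref{smallorder}, every $p'$-element with a nonzero fixed vector has small order.

\step{1}{The proposition holds if $X$ is primitive.}

An abelian $p'$-subgroup of $X$ has a subgroup with cyclic quotient that fixes a nonzero vector. So if $X$ contains $C_m\times C_m$ with $p\nmid m$, then $m$ is small. Hence alternating components are small. Components of Lie type in characteristic other than $p$ are small by \cite{LS}.

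Consider a component of Lie type in characteristic $p$, of rank $r$ over $\FF_{q_0}$, and not of type $A_1$, ${}^2B_2$ or ${}^2G_2$. It contains $C_m\times C_m$ with $p\nmid m$ and $m\ge cq_0^{cr}/r$, for an absolute $c>0$. For large $r$ this subgroup lies in a Levi subgroup of type $A$. For bounded $r$ it lies in a maximally split torus, or in the torus of order $(q_0+1)^2$ in type ${}^2A_2$. So this component is small too.

Let $S=S_1\cdots S_b$ be the product of the components of types $A_1(q_i)$, ${}^2B_2(q_i)$, ${}^2G_2(q_i)$ in characteristic $p$ with $q_i>9$. Put $u_i=1,2,3$ respectively. With $Z$ as in Lemma~\ref{primitive}, we have $|V|\le\Lambda|SZ|$. If $b=0$, then $V$ is one-dimensional over the field spanned by $Z$, and (ii) holds.

Suppose that $b\ge1$. Let $U$ be an irreducible $SZ$-submodule, with endomorphism field $\FF_q$ and dimension $e$ over $\FF_q$. Then $|V|=q^{e'}$ for a multiple $e'$ of $e$. Let $T_i$ be a split torus of $S_i$, and put $T=T_1\cdots T_bZ$. A Sylow $p$-subgroup of $S$ fixes exactly one $\FF_q$-line of $U$ pointwise \cite{Cu}. The kernel of $T$ on this line has small exponent and rank at most $b+1$. Hence $|T|\le\Lambda q$ and $\prod q_i\le\Lambda q$. With $u=\max u_i$ we obtain
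\[q^{e'}=|V|\le\Lambda q\prod q_i^{2u_i}\le\Lambda q^{1+2u}.\]
So $q$ is not small, and $e'\le2u+1$.

The minimal degrees for the three types are $2$, $4$ and $7$ (see \cite{Lu}). Therefore $b=1$, $V=U$, and $(u,e)$ is one of $(1,2)$, $(1,3)$, $(2,4)$, $(3,7)$. If $e$ is $3$ or $7$, then $T_1$ fixes a nonzero vector. Then $q_1$ is small and $q^e\le\Lambda q$, which is impossible. In the other two cases $U$ is a twist of the natural module, and (iii) follows.

\step{2}{$X$ is primitive.}

Otherwise write $V=W_1\oplus\dots\oplus W_d$, where $2\le d\le K$ and each $W_i$ is primitive for its stabilizer. Let $0\ne v\in W_1$ and $Y=\bC_X(v)$. Then $Y$ has at most $K$ classes of $p'$-elements, and at most $dK$ orbits on $W_2\oplus\dots\oplus W_d$. Considering supports, Lemma~\ref{sets} gives $d=(\log K)^{O(1)}$. So $|W_2|$ is not small. Since $\kappa(\bN_X(W_2),W_2)\le K$, Step~1 shows that $W_2$ is of type (ii) or (iii).

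The group $\bar Y$ induced on $W_2$ by $\bN_Y(W_2)$ has at most $d^2K$ orbits, and its $p'$-elements have small order. In type (ii), it follows that $\bar Y$ is small. In type (iii), $\bar Y\cap S$ has small index in $\bar Y$. By the subgroup lists of Dickson \cite[II.8]{Hu} and Suzuki \cite{Su}, the $p'$-part of $|\bar Y\cap S|$ is small, while $|S|_p\le|W_2|^{1/2}$. In both types $|W_2|\le\Lambda|W_2|^{1/2}$, a contradiction.
\end{proof}

\section{Groups with few classes}\label{structure}

From now on we fix a sufficiently small $\delta>0$, on which implied constants may depend. We consider a group $G_0$ for which $k=k(G_0)$ is large and $k\le\log|G_0|$. Put $L=\log k$ and $K=L^{C_0}$, where $C_0$ is a large absolute constant. So ``small'' now means at most $\exp((\log L)^{O(1)})$. We omit integer parts where they make no difference.

For a $p$-group $P$ with lower central series $(\gamma_i)$, we call $\gamma_l/\gamma_{l+1}$ the $l$th \emph{layer}. An element of $\gamma_l\setminus\gamma_{l+1}$ has \emph{level} $l$. We put $\gamma_i=P$ for $i\le1$.

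\begin{theorem}\label{reduction}
The group $G_0$ has a quotient $G$ with a normal $p$-subgroup $P$, and there is a power $q$ of $p$, for which the following hold. Here $n$ is the least integer with $\gamma_n=1$, $\|X\|=\log_q|X|$, and $\eta=nq^{-1/2+2\delta}$.
\begin{itemize}
\item[(i)] $\log|P|=(1-o(1))\log|G_0|$ and $\log|G:P|\le L^4$. The prime $p$ is small, $L^{1-o(1)}\le\log q\le2L$, and $k/L^6\le n\le k$.
\item[(ii)] $\|\gamma_i/\gamma_j\|$ differs from $j-i$ by at most $\eta$, for $1\le i\le j\le n$.
\item[(iii)] Some levels are designated as \emph{good}. Every $u$ of good level $l$ satisfies $\|\bC_P(u)\|\le l+2\eta$, and the sum of $\|\gamma_l/\gamma_{l+1}\|$ over the other levels is at most $\eta$.
\item[(iv)] All but $o(n)$ layers have the property that $\|\bC_P(x_{p'})\|\ge n/\Lambda$ for every $x\in G$ fixing a nontrivial element of the layer.
\item[(v)] The exponent of $\gamma_{n/(pL)}$ is small. If $A$ is an abelian section $\gamma_i/\gamma_j$ with $\|A\|\ge n/5$, then $\|A/pA\|\ge n/O(\log L)$.
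\end{itemize}
\end{theorem}

\begin{proof}
We divide the proof into seven steps.

\step{1}{Reduction to one prime.}

By Lemma~\ref{fitting}, each chief factor of $G_0$ in $\bF(G_0)$ has order at most $k|G_0:\bF(G_0)|\le2^{L^5}$. If $\mathbf O_r(G_0)$ contains $\ell_r$ chief factors, then $\prod_r(\ell_r+1)\le k$. Choose $p$ with $\ell_p$ maximal. Then $\log|\mathbf O_{p'}(\bF(G_0))|\le L^6\sqrt k$. Put
\[G=G_0/\mathbf O_{p'}(\bF(G_0)),\qquad P=\mathbf O_p(G),\qquad H=G/P.\]
We have $k(G)\le k$, $\log|H|\le L^4$ and $\log|P|=(1-o(1))\log|G_0|\ge k/2$. Each layer is an $H$-module of order at most $k|H|\le2^{L^5}$. Thus $k/L^6\le n\le k$.

Let $V=N/M$ run over the factors of a chief series of $G$ refining $(\gamma_i)$. A pair counted by $\kappa(H,V)$ lifts to an element of $G$ whose $p$-part lies in $N\setminus M$. Hence $\sum_V\kappa(H,V)\le k$. Call $V$ \emph{cheap} if $\kappa(H,V)\le K$. The product $B$ of the orders of the other factors satisfies $\log B\le kL^5/K$. If $V$ is cheap, then $\bC_H(V)$ contains at most $K$ classes of $p'$-elements of $H$.

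\step{2}{Every cheap factor is small or is of type (ii) in Proposition~\ref{classify}.}

Suppose that a cheap factor $V$ is of type (iii) and is not small, so that $q_1$ is not small. The last term $D$ of the derived series of $H$ maps onto $S$. Let $V'$ be any cheap factor. By Lemma~\ref{smallorder}, the image of $\bC_D(V')$ on $V$ does not contain $S$, so it lies in $\bZ(S)$. Hence $V'$ is of type (iii) and $D/\bC_D(V')\cong S$. Since $S$ has trivial Schur multiplier, $\bC_D(V')=\bC_D(V)$.

Put $\ell=2$ if $p$ is odd, $\ell=3$ if $p=2$ and $S=\SL_2(q_1)$, and $\ell=5$ if $S=\Sz(q_1)$. Elements of order $\ell$ of $S$ have no nonzero fixed vectors on the natural module. So there is an $\ell$-element $t\in G$ such that $\Theta=1+t+\dots+t^{\ell-1}$ annihilates every cheap factor.

Fix $\nu\ge1$. Put $N_u=\gamma_{u\nu}$ and $\mathcal L_u=N_u/N_{u+1}$, and let $\mathcal L$ be the Lie ring $\bigoplus_{u\ge1}\mathcal L_u$. By coprime action, $|\Theta\mathcal L_u|\le B$. By Higman's theorem \cite{Hi}, a Lie ring with a fixed-point-free automorphism of order $2$, $3$ or $5$ has class less than an absolute constant $m$.

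Choose $x_1,\dots,x_m\in\mathcal L_1$ at random. Consider the commutators whose entries are elements $x_i^{t^a}$ with $0\le a<\ell$ and distinct indices $i$. With probability at least $B^{-O(1)}$, all of them are annihilated by $\Theta$. Indeed, once $x_1,\dots,x_{i-1}$ are chosen, there are boundedly many new conditions, and they are additive in $x_i$. When they all hold, $[x_1,\dots,x_m]=0$. To see this, apply Higman's theorem to the subring generated by the $x_i^{t^a}\otimes X_i$ in $\mathcal L\otimes\mathbb Z[X_1,\dots,X_m]/(X_1^2,\dots,X_m^2)$.

On the other hand, $G/N_{u+2}$ has at most $k|G:N_{u+2}|$ commuting pairs. So random elements of $\mathcal L_u$ and $\mathcal L_1$ commute with probability at most $k|G:N_1|/(|\mathcal L_u||\mathcal L_{u+1}|)$. Let $\beta_u$ be the largest probability of a value of $[x_1,\dots,x_u]$. Then $\beta_1=1/|\mathcal L_1|$ and $\beta_{u+1}\le\beta_uk|G:N_1|/|\mathcal L_{u+1}|$. (This is similar to the count in \cite{Sh}.) For $g(\nu)=\log(k|G:\gamma_\nu|)$, the two estimates give
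\[g((m+1)\nu)\le m\,g(\nu)+O(\log B).\]
Take the least $i$ with $(1+1/m)^i\ge L^6$, and apply this $i$ times, starting from $\nu=\lceil k/(m+1)^i\rceil$. Since $g(\nu)\le\nu L^5$, we get $\log|P|\le O(k/L)+L^{O(1)}\log B$. This is false if $C_0$ is large.

\step{3}{Let $\bar H$ be the group induced by $G$ on the direct sum of the cheap factors. Stabilizers in $\bar H$ of nonzero vectors of cheap factors are small, and their union meets a small number of classes of $\bar H$.}

Take a minimal family $V_1,\dots,V_s$ of cheap factors on which $\bar H$ is faithful. The subgroups $\bigcap_{j\ne i}\bC_{\bar H}(V_j)$ generate their direct product, and none of them is a $p$-group. So $\bC_{\bar H}(V_1)$ contains $2^{s-1}$ classes of $p'$-elements, whence $s\le1+\log K$. By Step~2, $\bar H$ has an abelian normal $p'$-subgroup $T$ of small index and rank at most $s$. A stabilizer has at most $K$ classes of $p'$-elements, so it meets $T$ in at most $K|\bar H:T|$ elements. Thus it is small.

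If $h^e=1$, then the $T$-classes of elements $h'\in hT$ with $h'^e=1$ correspond to $H^1(C_e,T)$, which has order at most $e^s$. So the elements of small order form a small number of classes.

In particular, we can prune any family of $r$ cheap factors as follows. Remove the factors on which some class has a nonzero fixed vector, if that class has one on fewer than $r/\Lambda$ members of the family. For suitable $\Lambda$ only $o(r)$ factors are removed. Applied to the family of all cheap factors, this proves (iv).

\step{4}{The number $\ell_0$ of cheap factors is at most $k(\log L)^{O(1)}/L$, and $p$ is small.}

We have $\ell_0\ge k/L^6$, and the first $k/L^{12}$ layers contain $o(\ell_0)$ factors. So some abelian section $\gamma_\nu/\gamma_{2\nu}$ contains $\ell_0/O(\log L)$ cheap factors. By Lemma~\ref{norm} with $s=O(\log L)$, an elementary abelian normal section $V$ contains $\ell_0/O(\log L)^2$ of them. Prune these, and let $r$ be the number retained.

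For $x\in G$, let $w=\dim\bC_V(x)$, and let $d$ be the multiplicity of the eigenvalue $1$ of $x$ on $V$. The order of $x$ on $V$ is at least $d/w$. Let $X$ be the set of elements fixing a nonzero vector in a retained factor. For a suitable fixed $\Lambda$, we have $\dim V\le\Lambda r$, and $d\ge r/\Lambda$ for all $x\in X$.

For each $j$ with $2^j\le r/2$, cut a composition series of $V$ into consecutive sections, each with $2^j$ retained factors. Among them choose a family $\mathcal W_j$ of between $r/2^{j+2}$ and $r/2^j$ sections, each of dimension at most $4\Lambda2^j$. Put
\[\Sigma_j(x)=\sum_{W\in\mathcal W_j}(|\bC_W(x)|-1).\]
Each retained factor in $W$ gives an orbit on $W$ whose stabilizers lie in $X$. Hence $\EE_x\,1_X(x)\Sigma_j(x)\ge r/4$.

Now let $x\in X$ and $w_j=\min(w,4\Lambda2^j)$. The function $(p^u-1)/u$ is increasing, and $\sum_W\dim\bC_W(x)\le d$. Thus
\[\Sigma_j(x)\le\min\big(rp^w/2^j,\ dp^{w_j}/w_j\big).\]
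Use the first bound when $2^j\ge\Lambda w$, and the second otherwise. The terms with $2^j\ge\Lambda w$ or $4\Lambda2^j\le w/2$ add up to $O(dp^w/w)$. There are $O(\log\Lambda)$ other terms, each at most $dp^w/w$. Lemma~\ref{pairs} now gives $r\log r=O(k\log\Lambda)$, which is the bound on $\ell_0$.

Next let $W$ be a section of $V$ containing all but one of the retained factors. Suppose that $x$ has trivial image in $\bar H$. Then either $p$ divides the order of $x$ on $V$, or $|\bC_V(x)|\ge p|\bC_W(x)|$. By Step~3, such $x$ contribute at least $(r-1)/\Lambda$ to $\EE_x|\bC_W(x)|$. Lemma~\ref{pairs} gives $k\ge p(r-1)/\Lambda$, so $p$ is small.

\medskip
Let $V_0$ be a cheap factor of the largest order $q$. By Step~4, $\log q\ge L/(\log L)^{O(1)}$. Put $C=\bC_H(V_0)$. By Step~2, $H/C\le\GaL_1(q)$. Its intersection $T$ with $\FF_q^\times$ has order at least $q/\Lambda$, and the classes in $T$ have size at most $\log q$. Hence $q\le\Lambda k$, and (i) is proved.

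\step{5}{The simple sections and the elementary abelian $p$-sections of $H$ are small, apart from cyclic sections of order prime to $p$.}

A nonabelian composition factor of $H$ occurs in $C$, so its automorphism group has at most $K$ orbits on its $p'$-elements. A simple group of Lie type of rank $r$ over $\FF_{q_0}$ has more than $q_0^r/(17r^2)$ classes of $p'$-elements \cite{HM}. Together with the remark on alternating groups in Section~\ref{linear}, this shows that all nonabelian simple sections of $H$ are small.

Let $\tilde C$ be the image of $C$ in $H/\Phi(H)$. As $\bF(H)$ is a $p'$-group, $\bF^*(\tilde C)$ is a direct product of minimal normal subgroups $M_i$ of $H/\Phi(H)$, none of which is a $p$-group. There are at most $\log K$ of them. Each $M_i$ is a direct product of factors permuted by $H$, and these factors are either nonabelian simple groups or primitive modules for their stabilizers. Every set of factors is the support of a $p'$-element. So by Lemma~\ref{sets} there are $(\log L)^{O(1)}$ factors.

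By Lemma~\ref{primitive}, the group induced by $H$ on $M_i$ has an abelian normal subgroup of small index and rank $(\log L)^{O(1)}$. The centralizer of $\bF^*(\tilde C)$ in $\tilde C$ is a $p'$-group, and $H/C$ is metacyclic. So the $p$-sections of $H$ have rank $(\log L)^{O(1)}$. Since $p$ is small, the claim follows.

\step{6}{Part (ii) holds.}

Let $V$ be a chief factor in $P$ with $\kappa(H,V)\le q^{1/2-\delta}$. We claim that $|V|=q$ and that $C$ induces a small group on $V$.

Write $V$ as a direct sum of at most $L^5$ conjugates of a subspace $W$ that is primitive for its stabilizer. Let $X$ and $Y$ be the groups induced on $W$ by $\bN_H(W)$ and $\bN_C(W)$. By Step~5 and Lemma~\ref{primitive}, $X$ has a cyclic normal subgroup $Z$ of small index. By Lemma~\ref{smallorder}, $Y\cap Z$ is small, and hence so is $Y$.

The image of $\bC_H(W)$ in $H/C$ contains at least $q/(\Lambda|Z|)$ elements of $T$. So $\kappa(H,V)\ge q/(\Lambda|Z|)$, which gives $|Z|\ge q^{1/2+\delta}/\Lambda$. Also $|Z|$ divides $|Y||H:C|$, so $\gcd(|Z|,q-1)>q^{1/2}$. Thus the field spanned by $Z$ contains $\FF_q$, and $|W|$ is a power of $q$.

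If $|V|\ne q$, then $W$ or the sum of two of its conjugates has order at least $q^2$. A subgroup of small index in $H$ stabilizes the one or two summands, and induces on their sum a group of order at most $\Lambda q$. Then $H$ has at least $q/\Lambda$ orbits on $V$, a contradiction. This proves the claim.

Suppose next that a layer has a section with two composition factors $V,V'$, both as in the claim. The group induced by $H$ on $V\oplus V'$ has order at most $\Lambda q$. The kernel induces an elementary abelian $p$-group on the section, and this group is small by Step~5. So the layer has at least $q/\Lambda$ orbits. We conclude that at most $2kq^{-1/2+\delta}$ layers have order different from $q$. Since every layer has order at most $2^{L^5}$, part (ii) follows.

\step{7}{Parts (iii) and (v) hold.}

Call $l$ good if the elements of level $l$ lie in at most $\sqrt k$ classes of $G$. At most $\sqrt k$ levels are not good, and $L^6\sqrt k\le\eta$. Let $u$ have good level $l$, and let $N/M$ be a factor of our chief series below $\gamma_{l+1}$. If $|\bC_{G/M}(u)|>|\bC_{G/N}(u)|$, then some element of $uN$ is not conjugate to $u$ modulo $M$. Different factors give different classes of level $l$. Hence $\log|\bC_G(u)|\le\log|G:\gamma_{l+1}|+L^5\sqrt k$, and (iii) follows.

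Let $i\ge n/(2pL)$ and $A=\gamma_i/\gamma_{2i}$. By Lemma~\ref{norm}, there is a small $p^{2s}$ with $\log|p^{2s}A|\le i/2$. Commutating $i/2$ times with $P$ annihilates $p^{2s}A$, so $\gamma_{3i/2}/\gamma_{2i}$ has exponent at most $p^{2s}$. As $\gamma_{n/(pL)}$ is covered by $O(\log(pL))$ such sections, its exponent is small. The last assertion of (v) follows from Lemma~\ref{norm} with $s=O(\log L)$.
\end{proof}

\section{Centralizers along the lower central series}

We keep the notation of Theorem~\ref{reduction}, and call $\|X\|$ the \emph{size} of $X$. For $y\in G$ and $i\le i'\le j$, put
\begin{gather*}
w_y(i,j)=\|\bC_{\gamma_i/\gamma_j}(y)\|,\qquad \phi_y(j)=w_y(1,j),\\
\mu_y(i,i';j)=w_y(i,j)-w_y(i',j).
\end{gather*}
So $\mu_y(i,i';j)$ is the size of the image of $\bC_{\gamma_i/\gamma_j}(y)$ in $\gamma_i/\gamma_{i'}$. It is additive in the interval $[i,i')$ and nonincreasing in $j$. The function $w_y$ increases with the interval $[i,j)$, and moving an endpoint by $s$ changes it by at most $s+\eta$. We drop the subscript $y$ when it is clear.

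\begin{lemma}\label{translate}
Let $y\in G$, and let $u$ have good level $l$.
\begin{itemize}
\item[(i)] If $l+j\le n$, then the fibres of the map $P/\gamma_j\to P/\gamma_{l+j}$, $g\mapsto[u,g]$, have size $O(\eta)$.
\item[(ii)] If $[u,y]\in\gamma_{l+j-i}$ and $l+i'\le n$, then
\[\mu(i+l,i'+l;j+l)\ge\mu(i,i';j)-O(\eta).\]
\item[(iii)] Let $F$ be a $y$-invariant subgroup of $P/\gamma_d$, where $d\le n$. Put $F_i=F\cap(\gamma_i/\gamma_d)$ and $w^F(i,j)=\|\bC_{F_i/F_j}(y)\|$. Suppose that $\|F_i/F_j\|$ is within $\eta'\ge\eta$ of $\sigma(j-i)$ for $1\le i\le j\le d$. Then $w^F(i,j)\le w^F(1,j-i)+O(\eta')$.
\item[(iv)] For every normal subgroup $N$ of $P/\gamma_d$ there is an $i$ such that $N\cap(\gamma_i/\gamma_d)$ has index $q^{O(\eta)}$ in both $N$ and $\gamma_i/\gamma_d$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The centralizer of $u$ in $P/\gamma_{l+j}$ has size at most $l+2\eta$. It contains $\gamma_j/\gamma_{l+j}$, which has size at least $l-\eta$.

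(ii) If $g\in\gamma_i$ is fixed by $y$ modulo $\gamma_j$, then $[u,g]\in\gamma_{i+l}$ is fixed modulo $\gamma_{j+l}$. Now apply (i) with $i'$ in place of $j$.

(iii) We may assume that $\bC_{F_i/F_j}(y)$ contains an element $v$ of good level. Take its level $l'$ minimal, so that $w^F(i,j)\le w^F(l'+1,j)+O(\eta)$. The group $B=F/F_{j-l'}$ acts by conjugation on the coset $vF_{l'+1}/F_j$. By (i) the stabilizers have size $O(\eta)$, so there are $q^{O(\eta')}$ orbits. If an orbit contains a $y$-fixed point with stabilizer $S$, then its fixed points correspond to the cosets $Sg$ with $g^yg^{-1}\in S$. There are at most $|\bC_B(y)|$ such cosets. Since $y$ has $q^{w^F(l'+1,j)}$ fixed points on $vF_{l'+1}/F_j$, the bound follows.

(iv) Let $i$ be the least good level of an element of $N$, or $i=d$ if there is none. The class of such an element lies in $N\cap(\gamma_i/\gamma_d)$ and has size at least $d-i-O(\eta)$.
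\end{proof}

The next lemma says that if many elements at one place are fixed by $y$ to a large depth, then such elements occur everywhere.

\begin{lemma}\label{spread}
Let $0<\theta<1$ and $j\le n$. Suppose that $\mu_y(i,i';j)\ge\kappa$, where $\theta\kappa\ge L^6\eta$ and $\theta(j-i')\ge L^3$. Then there is a $d$ with $j-i'\le d\le n$ such that
\[\mu_y\big(D-\theta d,\,D;\,D+(1-\theta)d\big)\ge\theta\kappa/L^5\qquad\text{for }\theta d\le D\le n.\]
\end{lemma}

\begin{proof}
Partition $[i,i')$ into $O(L^3/\theta)$ intervals $[i_1,i_1+s_1)$ with $s_1\le\theta(j-i_1)/L^2$. One of them satisfies $\mu(i_1,i_1+s_1;j)\ge\kappa_1=\theta\kappa/O(L^3)$. Put $d=j-i_1$. Let $u\in\gamma_{i_1}$ be fixed modulo $\gamma_j$ and have the least possible good level $l$. Put $d_1=j-l\ge d-s_1$. By Lemma~\ref{translate}(ii) and (iii),
\[w(s_1,d_1)\le w(l+s_1,j)+O(\eta),\qquad w(l,j)\le w(1,d_1)+O(\eta).\]
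So $\mu(1,s_1;d_1)\ge\kappa_1-O(\eta)$. Hence there is a power of two $s\le s_1$ with $\mu(s,2s;d_1)\ge\kappa_2=\theta\kappa/O(L^4)$.

Let $C$ be a large constant. Call $a$ \emph{$r$-reachable} if
\[\mu\big(a,\,a+s;\,a+d_1-(r+1)s\big)\ge\kappa_2-Cr\eta.\]
Then $s$ is $0$-reachable, and $r$-reachable implies $(r+1)$-reachable. Let $a$ and $a'$ be $r$-reachable, with $r=O(L)$. There is an element of good level $l'\in[a',a'+s)$ fixed modulo $\gamma_{l'+d_1-(r+2)s}$. By Lemma~\ref{translate}(ii), $a+l'$ is $(r+1)$-reachable, provided that $a+l'+s\le n$.

We claim that for $s\le D'\le n-s$ the interval $(D'-2s,D']$ contains an $O(\log D')$-reachable point. This is clear if $D'<3s$. Otherwise take such a point $a$ for $\lfloor(D'-s)/2\rfloor$. The operation above with $a'=a$ gives a point in $(D'-6s,D']$. At most four further operations with $a'=s$ bring it into $(D'-2s,D']$. This proves the claim. The lemma follows by taking $D'=D-s$, since $s\le\theta d/L^2$.
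\end{proof}

Put $\tau=n\exp(-L^{1/2})$ and $\tau'=n\exp(-L^{1/3})$.

\begin{proposition}\label{homogeneous}
Let $y\in G$.
\begin{itemize}
\item[(i)] $w_y(i,j)=\phi_y(j-i)+O(\tau)$ for $1\le i\le j\le n$.
\item[(ii)] $\phi_y(d+s)-\phi_y(d)\ge\phi_y(d'+s)-\phi_y(d')-O(\tau)$ for $d\le d'\le n-s$.
\item[(iii)] $\phi_y(d+s)-\phi_y(d)\ge\frac{s}{2n}(\phi_y(n)-\phi_y(d))-O(\tau)$ for $d\le n-s$.
\end{itemize}
\end{proposition}

\begin{proof}
The upper bound in (i) is Lemma~\ref{translate}(iii) with $F=P$. For the lower bound we may assume that $i\ge\tau$ and $\phi(j-i)\ge3\tau$. Let $d_0$ be maximal with $\phi(d_0)\le\phi(j-i)-\tau$. The upper bound gives $\mu(1,j-i-d_0;j-i)\ge\tau/2$. Apply Lemma~\ref{spread} with $\theta=\tau/n$ and $D=i$. It gives an element of good level $l\in[i-\tau,i)$ that is fixed modulo $\gamma_{l+d_0-\tau}$. By Lemma~\ref{translate}(ii), $w(l+1,l+d_0-\tau)\ge\phi(d_0-\tau)-O(\eta)$. This proves (i).

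By (i), $\phi(d+s)-\phi(d)=\mu(1,s;d+s)+O(\tau)$, and $\mu(1,s;d+s)$ is nonincreasing in $d$. This is (ii). For (iii), cover $[d,n]$ by at most $2n/s$ subintervals of length $s$.
\end{proof}

Now put $c=(1-\delta)n$ and $A=\gamma_{c/2}/\gamma_c$. Write the abelian group $A$ additively, and let $A_i=\gamma_i/\gamma_c$ for $i\ge c/2$. Put $E=\min(\|A/pA\|,c/2)$. By Theorem~\ref{reduction}(v), $E\ge n/O(\log L)$.

Apply Lemma~\ref{translate}(iv) to the kernel of multiplication by $p$ on $A$. It shows that this kernel meets $A_i$ in a subgroup of size $\min(E,c-i)+O(\eta)$. Applying the same lemma to $p^jA_i$, we find that
\begin{equation}\label{shift}
p^jA_i\cap A_{i+jE}\ \text{ has index }q^{O(j\eta)}\text{ in both }p^jA_i\text{ and }A_{i+jE},
\end{equation}
where $A_i=0$ for $i\ge c$.

\begin{lemma}\label{affine}
Let $z\in G$ satisfy $z_p^{p^j}\in\gamma_c$, where $j\ge0$ and $c-2jE\ge E$. Then on $[jE,c-jE]$ the function $\phi_z$ is within $\tau'$ of an affine function of slope at least $(\phi_z(n)-\phi_z(jE))/2n-\tau'/n$.
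\end{lemma}

\begin{proof}
Put $s=\sqrt{\tau n}$, $l=c-jE$, $M=A_{l-s}$ and $\bar M=M/[M,z]$. By \eqref{shift} and Proposition~\ref{homogeneous}(i),
\[\|p^j\bar M\|=\|\bar M\|-\|\bar M/p^j\bar M\|=\phi(jE+s)-\phi(jE)+O((j+1)\tau).\]
Let $\pi:M\to p^j\bar M$ be the map induced by multiplication by $p^j$. By \eqref{shift}, $\|\pi(A_l)\|=O(j\eta)$.

Suppose that $v\in M$ has the form $[z,g]$ with $g\in P/\gamma_c$. Then $zv$ is conjugate to $z$ in $G/\gamma_c$, so it has the same order $e$. Hence $\sum_{i<e}z^iv=0$, and therefore $\pi(v)=0$. The proportion of elements of $M/A_l$ that have the form $[z,g]$ is exactly $q^{\phi(l-s)-\phi(l)}$. Consequently
\[\phi(l)-\phi(l-s)\ge\phi(jE+s)-\phi(jE)-O((j+1)\tau).\]
By Proposition~\ref{homogeneous}(ii), all increments of $\phi$ over intervals of length $s$ in $[jE,l]$ agree up to $O((j+1)\tau)$. Since $j=O(\log L)$, this proves the first assertion. The bound on the slope comes from Proposition~\ref{homogeneous}(iii).
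\end{proof}

\section{Elements of small order}\label{orders}

The following is the key step for odd primes.

\begin{proposition}\label{root}
Let $y\in G$ and $0\le d_1<d_2\le c$, with $d=d_2-d_1\ge E$. Suppose that on $[d_1,d_2]$ the function $\phi_{y^p}$ is within $\tau'$ of an affine function of slope $\sigma\ge\exp(-L^{1/4})$. Put $b=(1-\delta)d/p$. Then
\[\phi_y(n)-\phi_y(b)\ge\sigma n/\Lambda,\]
where the small number $\Lambda$ does not depend on $y$, $d_1$, $d_2$ or $\sigma$.
\end{proposition}

\begin{proof}
Let $F$ be the image of $\bC_{P/\gamma_{d_2}}(y^p)$ in $P/\gamma_d$, and define $F_i$ and $w^F$ as in Lemma~\ref{translate}(iii). The group $F$ is $y$-invariant and is centralized by $y^p$. By Proposition~\ref{homogeneous}(i),
\[\|F_i/F_j\|=\sigma(j-i)+O(\tau')\qquad(1\le i\le j\le d).\]
Put
\[\kappa=\phi_y(n)-\phi_y(b)+\tau',\qquad a=\delta d/(3p),\qquad M_i=F_{b+ia}\quad(i\ge1).\]
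Then $M_U=1$ for $U=\lceil3p/\delta\rceil$. By Theorem~\ref{reduction}(v), the exponent $e$ of $M_1$ is small.

\step{1}{Most elements of $M_i/M_{i+1}$ are commutators with $y$.}

Let $C_i=\{g\in F_{ia}:[y,g]\in M_i\}$. The map $g\mapsto[y,g]$ is a homomorphism $C_i\to M_i/M_{i+1}$. Its cokernel has size
\[w^F(ia,b+(i+1)a)-w^F(ia,b+ia).\]
We claim that this is $O(\kappa)$. By Proposition~\ref{homogeneous}(i), $\mu_y(1,j-b;j)=O(\kappa)$ for $b\le j\le d$. So $w^F(j-b,j)\ge w^F(1,j)-O(\kappa)$. Taking $j=b+ia$, we see that the second term is at least $w^F(1,b)-O(\kappa)$. Taking $j=d$ and using Lemma~\ref{translate}(iii), we see that the first term is at most
\[w^F(1,d)\le w^F(d-b,d)+O(\kappa)\le w^F(1,b)+O(\kappa).\]
This proves the claim. Each cokernel therefore has $O(\kappa L)$ generators.

\step{2}{Conjugacy to $y$ follows from few congruences of low degree.}

Consider maps from a cube $\{0,1\}^{N'}$ to $F$, under pointwise multiplication. Let $\mathcal M_i$ be the group generated by the maps $g^{\epsilon^I}$ with $I\ne\emptyset$ and $g\in M_{\max(i,|I|)}$. If $J\neq\emptyset$ and $h\in F_{|J|a}$, then $[\mathcal M_i,h^{\epsilon^J}]\le\mathcal M_{i+1}$.

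We claim that for each $\Phi\in\mathcal M_i$ there are $O((U-i)\kappa L)$ integer polynomials, of degree at most $U$ and without constant term, such that $y\Phi(\epsilon)$ is $F$-conjugate to $y$ whenever they all vanish modulo $e$ at $\epsilon$. We use downward induction on $i$, the case $i=U$ being trivial.

Modulo $\mathcal M_{i+1}$, we have $\Phi=\prod_{1\le|I|\le i}m_I^{\epsilon^I}$ with $m_I\in M_i$. Let $o_\beta\in M_i$ lift generators of the cokernel in Step~1. Write
\[m_I\equiv[y,g_I]^{-1}\prod_\beta o_\beta^{c_{I\beta}}\pmod{M_{i+1}},\qquad g_I\in C_i.\]
Put $\Gamma=\prod_Ig_I^{\epsilon^I}$ and $f_\beta=\sum_Ic_{I\beta}\epsilon^I$. Then
\[(y\Phi)^\Gamma=y\,[y,\Gamma]\,\Phi^\Gamma=y\Big(\prod_\beta o_\beta^{f_\beta}\Big)\Phi'\qquad\text{with }\Phi'\in\mathcal M_{i+1}.\]
The polynomials $f_\beta$, together with those for $\Phi'$, have the required property.

\step{3}{There are many elements almost fixed by $y$.}

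The element $y$ acts with order dividing $p$ on the abelian group $M_1/M_2$, so $(y-1)^{pe}$ annihilates this group. Hence $\|\bC_{M_1/M_2}(y)\|\ge\sigma a/(2pe)$. Put $\omega=a/(8pe)$. The last $\omega$ levels of $M_1/M_2$ account for at most half of this size. So there is a $b'$ with $b+a\le b'\le b+2a-\omega$ such that the image of $\bC_{F_{b'}/F_{b'+\omega}}(y)$ modulo $F_{b'+\omega/p}$ has size at least $\sigma n/\Lambda$. Note that $pb'+\omega\le d$.

Choose elements along a composition series of this image that refines the levels, omitting those whose level is not good. We obtain $h_1,\dots,h_N\in F_{b'}$, with $N\ge\sigma n/\Lambda$, all fixed by $y$ modulo $F_{b'+\omega}$. The products $h(\epsilon)=h_1^{\epsilon_1}\cdots h_N^{\epsilon_N}$ are distinct modulo $F_{b'+\omega/p}$. For $\epsilon\ne0$, the element $h(\epsilon)$ has a good level less than $b'+\omega/p$.

\step{4}{Conclusion.}

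Apply Step~2 to the $2p$ maps $(\epsilon,\epsilon')\mapsto h(\epsilon)^sh(\epsilon')^{s'}$ on $\{0,1\}^{2N}$, where $0\le s<p$ and $s'\in\{0,1\}$. By Lemma~\ref{warning}, there are at least $2^{2N-R}$ points, with $R\le\Lambda\kappa$, at which all the elements $yh(\epsilon)^sh(\epsilon')^{s'}$ are $F$-conjugate to $y$. All of them then have $p$th power $y^p$. At these points Lemma~\ref{engel} gives
\[[h(\epsilon'),{}_{p-1}h(\epsilon)]\in\gamma_{pb'+\omega}.\]

If $N\ge R+1$, then some $\epsilon\ne0$ occurs with at least $2^{N-R-1}$ values of $\epsilon'$. Let $l$ be the level of $h(\epsilon)$. Commutating $p-1$ times with $h(\epsilon)$ is a homomorphism
\[\gamma_{b'}/\gamma_{b'+\omega/p}\longrightarrow\gamma_{b'+(p-1)l}/\gamma_{b'+(p-1)l+\omega/p}.\]
Its kernel contains these $h(\epsilon')$, and has size $O(p\eta)$ by Lemma~\ref{translate}(i). So in any case $N\le R+\Lambda\eta$. Thus $\kappa\ge\sigma n/\Lambda$. Since $\tau'$ is negligible in comparison, the proposition follows.
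\end{proof}

\begin{theorem}\label{order}
Let $Q$ be a power of $p$ with $q^\delta\le Q\le q^{1/2-3\delta}$, and put $m=(1-5\delta)n/Q$. Let $W=\gamma_D/\gamma_{D+m}$, where $c\le D\le n-m$. If $x\in G$ satisfies $\|\bC_P(x_{p'})\|\ge n/\Lambda$ and $x_p^Q\in\gamma_c$, then
\[|\bC_W(x)|\le|\bC_P(x)|/k.\]
\end{theorem}

\begin{proof}
Put $z_j=x^{Q/p^j}$. Only values $j=O(\log L)$ will occur, and for them $p^j$ is small, so that $p^j\le Q$. We have $z_{j+1}^p=z_j$, and the $p$-part of $z_j$ has order dividing $p^j$ modulo $\gamma_c$. The functions $\phi_{z_0}$ and $\phi_{x_{p'}}$ agree on $[0,c]$. By Lemma~\ref{affine} applied to $x_{p'}$, they are within $O(\tau')$ of $d\mapsto\sigma d$ there, for some $\sigma\ge1/\Lambda$.

\step{1}{There are $j$ and $b\le E$ such that}
\begin{equation}\label{deep}
p^jb\ge(1-\delta)c\qquad\text{and}\qquad\phi_{z_j}(n)-\phi_{z_j}(b)\ge n/\Lambda.
\end{equation}

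First let $p=2$. Take the least $j$ with $c/2^j\le E$, and put $b=(1-\delta)c/2^j$. Applying Lemma~\ref{FS} $j$ times in $G/\gamma_c$ gives $\phi_{z_j}(c)\ge\sigma c/2^j-O(\tau')$. On the other hand, $\phi_{z_j}(b)\le\phi_{z_0}(b)\le\sigma b+O(\tau')$. So \eqref{deep} holds.

Now let $p$ be odd, and put $b_j=(1-\delta)(c-2(j-1)E)/p$. By Proposition~\ref{root} on the interval $[0,c]$, the second inequality in \eqref{deep} holds for $(1,b_1)$. Suppose that it holds for $(j,b_j)$ and that $b_j\ge jE$. Then $c\ge pjE$, so $c-2jE\ge E$. By Lemma~\ref{affine} and Proposition~\ref{root} on $[jE,c-jE]$, it holds for $(j+1,b_{j+1})$. Each step loses a fixed small factor, and there are at most $c/E=O(\log L)$ steps. So the total loss is small.

Let $j$ be the first index with $b_j<jE$, and put $b=\min(b_j,E)$. If $j=1$, then $pb=(1-\delta)c$. If $j\ge2$, then $b_{j-1}\ge(j-1)E$ gives $2(j-1)E\le2c/3$, so $p^jb_j\ge(1-\delta)c$. Also $b_j<jE$ gives
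\[(1-\delta)c<(pj+2j-2)E\le p^jE.\]
Thus \eqref{deep} holds in all cases.

\step{2}{Passage from $z_j$ to $x$.}

Put $Q'=Q/p^j$, $m'=\lfloor(1-\delta)b/Q'\rfloor$ and $J=c/2+b$. Let $V=\gamma_{c/2}/\gamma_J$. By \eqref{deep} and Proposition~\ref{homogeneous}(i) and (iii), the image of $\bC_V(z_j)$ modulo $\gamma_{J-Q'm'}$ has size at least $n/\Lambda$.

By \eqref{shift}, the kernel of multiplication by $p$ has index $q^{O(\eta)}$ in $V$. Let $V_0$ be the space of fixed points of $x_{p'}$ on this kernel. On $V_0$ we have $z_j-1=(x-1)^{Q'}$. So the image of $\ker(x-1)^{Q'}\le V_0$ modulo $\gamma_{J-Q'm'}$ still has size at least $n/\Lambda$.

Let $\kappa$ be the maximum of $\mu_x(c/2,i-m';i)$ over $c/2+m'\le i\le J$. We claim that the image of $\ker(x-1)^r$ modulo $\gamma_{J-rm'}$ has size at most $r\kappa$, for $r\le Q'$. Assume this for $r$. Then a subgroup of index at most $q^{r\kappa}$ in $\ker(x-1)^{r+1}$ is fixed by $x$ modulo $\gamma_{J-rm'}$. The image of that subgroup modulo $\gamma_{J-(r+1)m'}$ has size at most $\kappa$. This proves the claim by induction. Therefore
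\[\kappa\ge\frac{n}{\Lambda Q}\ge\frac{\eta q^\delta}{\Lambda}.\]

Finally, \eqref{deep} gives $(1-\delta)m'\ge m$. Lemma~\ref{spread} with $\theta=\delta$ yields
\[\phi_x(n)\ge w_x(D,D+m)+\mu_x(1,D;D+m)\ge\|\bC_W(x)\|+\delta\kappa/L^5.\]
The last term exceeds $L$, and the theorem follows.
\end{proof}

\section{The logarithmic bound}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $G_0$ be a large finite group. By Landau's theorem $k=k(G_0)$ is large, and we may assume that $k\le\log|G_0|$. We use the notation of the last three sections. Put $N=\gamma_c$, and let $o(x)$ be the order of $xN$ in $G/N$.

Let $Q$ and $m$ be as in Theorem~\ref{order}. There is a section $W=\gamma_D/\gamma_{D+m}$ of $N$ in which at least $(1-\delta)m$ layers have the property in Theorem~\ref{reduction}(iv). Each of these layers gives an orbit of $G$ on $W$ whose stabilizers consist of elements $x$ with $\|\bC_P(x_{p'})\|\ge n/\Lambda$. So such elements contribute at least $(1-\delta)m$ to $\EE_x|\bC_W(x)|$. By Theorem~\ref{order}, those among them with $o(x)_p\le Q$ contribute at most $\EE_x|\bC_G(x)|/k\le1$. Since $|\bC_N(x)|\ge|\bC_W(x)|$, we get
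\[\frac1{|G|}\sum_{o(x)_p>Q}|\bC_N(x)|\ge(1-7\delta)\frac nQ.\]

For a power $Q>1$ of $p$, we have $\psi(pQ)-\psi(Q)=(p-1/p)Q$. Hence $\psi(o(x))$ is at least the sum of $(p-1/p)Q$ over the powers $Q$ of $p$ with $1<Q<o(x)_p$. As $p$ is small, Theorem~\ref{order} applies to at least $(1/2-5\delta)\log_pq$ powers $Q$. Lemma~\ref{pairs} now gives
\[k\ge k(G)\ge(1-7\delta)\Big(\frac12-5\delta\Big)\frac{p-1/p}{\log p}\;n\log q.\]
We have $(p-1/p)/\log p\ge3/2$ for every prime $p$. By Theorem~\ref{reduction}(i) and (ii), $n\log q=(1-o(1))\log|G_0|$. Taking $\delta$ sufficiently small in terms of $\epsilon$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Apply Theorem~\ref{B} with $\epsilon=1/20$, and note that $7/10>\ln2$.
\end{proof}

\end{document}
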